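\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Sinf}{\mathcal{S}_{\infty}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{defprop}[proposition]{Definition-Proposition}
\newtheorem{assumption}[proposition]{Assumption}
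\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[A Hartogs principle at $p$]{A Hartogs principle for $p$-adic
automorphic forms on Hodge-type Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the automorphic forms on a Hodge-type Shimura variety which
overconverge along the Hodge--Tate preimage of a connected closed subvariety $Z$
of the flag variety are all classical if and only if $Z$ is non-constant in
every factor of the flag variety. No condition on slopes, weights or Hecke
eigenvalues is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical automorphic form is a section of a vector bundle on a whole Shimura
variety, while a $p$-adic one is defined only on an analytic part of it. The
classicality problem asks when a form of the second kind is of the first kind.
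Here we ask when the domain of definition alone forces this.

Let $(G,X)$ be a Shimura datum of Hodge type such that $G^{\mathrm{ad}}$ has no
$\Q$-factor $\mathrm{PGL}_2$, and let $S_K$ be the Shimura variety of level
$K=K_pK^p$ over $C=\mathbb{C}_p$. We impose no condition on $p$. In \cite{Sch}
and \cite{CS}, Scholze and Caraiani--Scholze constructed the Hodge--Tate period
map $\pi$ from the Shimura variety of infinite level at $p$ to a flag variety
$\Fl$. For a compact analytic domain $V\subset\Fl^{\an}$ and small $K_p$, the set
$\pi^{-1}(V)$ descends to a domain $S_K(V)\subset S_K^{\an}$. A form is
\emph{overconvergent along} a closed subvariety $Z\subset\Fl$ if it is defined on
$S_K(V)$ for some neighbourhood $V$ of $Z$. For Siegel varieties, a
$\Q_p$-rational point $Z$ gives the usual overconvergent forms. Schubert
varieties give the larger loci used in higher Hida and Coleman theory.

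In \cite{Col}, Coleman proved that overconvergent elliptic modular forms of small
slope are classical. Analytic continuation by $U_p$ was developed by
Buzzard--Taylor \cite{BT} and Kassaei \cite{Kas}, and carried to higher dimension
by Bijakowski--Pilloni--Stroh \cite{BPS}. In \cite{Pil}, Pilloni studied the
locus of the Siegel threefold of Klingen level where the level subgroup is
multiplicative, which corresponds to $Z=\PP^1$, and proved classicality in small
slope. Boxer and Pilloni proved small slope theorems for general Bruhat strata in
\cite{BP}.

In \cite{Pan}, Pan replaced the slope condition by a condition on the Galois
representation of an eigenform; see also \cite{Jia} for Hilbert modular forms.
All these results put a spectral condition on the form.

On the flag variety itself no such condition is needed. By theorems of Barth
\cite{Bar}, Hironaka--Matsumura \cite{HM}, Rossi \cite{Ros} and Chow \cite{Cho},
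meromorphic functions near a subvariety which generates a homogeneous space are
algebraic. This leads to the following question: \emph{for which $Z$ is every
form that is overconvergent along $Z$ classical?} We have not seen an answer
stated as a conjecture. To our knowledge the question was open already for the
multiplicative locus in genus two.

\subsection{}

Write $\Fl=\prod_i\Fl_i$, where $\Fl_i$ is the quotient of a simple factor of
$G^{\mathrm{ad}}_C$ by a maximal parabolic subgroup. A connected closed
subvariety $Z\subset\Fl$, possibly reducible, is \emph{non-degenerate} if its
image in each $\Fl_i$ has positive dimension. A section is \emph{classical} if it
comes from a global algebraic section on a finite \'etale cover of $S_K$, see
Definition \ref{def: classical}. For an automorphic vector bundle, this means
that it is a holomorphic automorphic form for an arithmetic group.

\begin{theorem}[Propositions \ref{prop: nondegenerate},
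\ref{prop: degenerate}]\label{thm: main}
Let $Z\subset\Fl$ be a connected closed subvariety. The following are
equivalent:
\begin{enumerate}
\item $Z$ is non-degenerate.
\item For every connected compact domain $V$ which is a neighbourhood of $Z$,
every $K$ for which $S_K(V)$ is defined, and every algebraic vector bundle $\EE$
on $S_K$, all sections of $\EE$ over $S_K(V)$ are classical.
\end{enumerate}
\end{theorem}

One cover works for all vector bundles and all sections.

\begin{theorem}[Proposition \ref{prop: nondegenerate}]\label{thm: hull}
Let $V$ be a connected compact domain which is a neighbourhood of a
non-degenerate $Z$. There are a finite \'etale morphism $S'\to S_K$ and a lift
$\sigma:S_K(V)\to S'^{\an}$ of the inclusion such that, for every vector bundle
$\EE$ on $S'$,
\[ \sigma^*:H^0(S',\EE)\xrightarrow{\ \sim\ }H^0(S_K(V),\sigma^*\EE). \]
\end{theorem}

In particular, connected finite \'etale covers of a component of $S'$ stay
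connected after pullback by $\sigma$. This is an analogue of Nori's weak
Lefschetz theorem \cite{Nor}. For general $G$ we do not prove that $S'$ is a
congruence cover.

\subsection{}

For Siegel varieties the cover can be absorbed into the level at $p$.

\begin{theorem}[Proposition \ref{prop: Siegel}]\label{thm: Siegel}
Let $G=\GSp_{2g}$ with $g\geq2$, and let $V$ be a connected compact domain which
is a neighbourhood of a complete curve in $\Fl$. Fix $K^p$ and let $K_p$ be small
enough. If $\UU$ is a connected component of $S_K(V)$ and $S_K^{\circ}$ is the
component of $S_K$ containing it, then
$H^0(S_K^{\circ},\EE)\to H^0(\UU,\EE)$ is bijective for every vector bundle
$\EE$.
\end{theorem}

\begin{corollary}[Corollaries \ref{cor: mult}, \ref{cor: rank zero}]
Let $g\geq2$. The following $p$-adic Siegel modular forms, of any algebraic
weight, are classical of the same tame level.
\begin{enumerate}
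\item Forms overconvergent along the locus where an isotropic level subgroup
$(\Z/p^n)^r$ is multiplicative, for $1\leq r\leq g-1$.
\item Forms on the tube of the $p$-rank zero locus.
\end{enumerate}
\end{corollary}

Part (1) fails for $r=g$, where $Z$ is a point.

\subsection{}

The map $\pi$ does not exist at finite level, but locally it is a uniform limit
of \emph{finite} morphisms $\pi_K$. Using characteristic polynomials along
$\pi_K$, we show that the maximum of a form on slightly thickened fibers of $\pi$
is plurisubharmonic on $\Fl$ (Proposition \ref{prop: psh}). For uniform algebras
over $\mathbb{C}$, results of this kind are due to Wermer and S\l odkowski, see
\cite{Slo}. We move the resulting estimates along chains of translates of $Z$, as
in Chow's work. The Schwarz lemma argument of Siegel \cite{Sie} and
Andreotti--Grauert \cite{AG} then bounds the number of forms, and shows that they
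are rational sections on a finite cover of $S_K$. Finally, the branch locus and
the polar locus are stable under the prime-to-$p$ Hecke correspondences, so both
are empty.

\section{Hulls of Hecke-stable domains}\label{sec: hull}

This section isolates the algebraic part of the argument. It uses two properties
of a domain, listed in Assumption \ref{ass}.

\subsection{Set up}

Fix an isomorphism $C\cong\mathbb{C}$ and an embedding of $(G,X)$ into the Siegel
datum of $\GSp_{2g}$. All tame levels lie in a principal congruence subgroup of
level at least $3$. Then $S=S_K$ is smooth of pure dimension $d$, and we assume
$d\geq1$. The minimal compactification $S_K^{\min}$ is normal and projective, and
the Hodge line bundle $\omega$ is ample on it. Its boundary has codimension at
least two, by our hypothesis on $G^{\mathrm{ad}}$.

Let $T\to S$ be finite \'etale and let $\EE$ be a vector bundle on $T$. Dualizing
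a presentation of $\EE^{\vee}$ gives a locally split exact sequence
\begin{equation}\label{eq: copres}
0\to\EE\to(\omega^a)^{\oplus m}\to(\omega^b)^{\oplus n},\qquad a,b\geq0.
\end{equation}
In particular $H^0(T,\EE)$ is finite dimensional.

Analytic spaces are taken in the sense of Berkovich, and \emph{domain} means
strictly $C$-analytic domain. We use two standard facts about normal spaces. A
section of a vector bundle on a connected normal space is zero if it vanishes on
a non-empty subdomain \cite{Con}. Sections extend uniquely across closed analytic
subsets of codimension at least two \cite{Lut}.

\begin{definition}\label{def: classical}
Let $\UU\subset S^{\an}$ be a connected domain and $\EE$ a vector bundle on $S$.
A section $f\in H^0(\UU,\EE)$ is \emph{classical} if there is a finite \'etale
$T\to S$ such that, on some connected component of the preimage of $\UU$, the
pullback of $f$ is the restriction of an element of $H^0(T,\EE)$. On a general
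domain we require this on each component.
\end{definition}

For $a\in G(\A_f^p)$, let $q_1,q_2:S_{K\cap aKa^{-1}}\to S$ be the two finite
\'etale maps of the Hecke correspondence. We have $q_1^*\omega\cong q_2^*\omega$.
A subset $B$ of $S$ or of $S^{\an}$ is \emph{Hecke-stable} if
$q_1^{-1}(B)=q_2^{-1}(B)$ for all $a$. The following is well known.

\begin{lemma}\label{lem: dense}
A nowhere dense, Zariski closed, Hecke-stable subset of $S$ is empty.
\end{lemma}
\begin{proof}
The prime-to-$p$ Hecke orbit of $[z,b]\in S(\mathbb{C})$ contains $[\gamma z,b]$
for all $\gamma\in G^{\mathrm{sc}}(\Q)$ whose image in $G(\Q_p)$ lies in
$b_pK_pb_p^{-1}$. By weak approximation these $\gamma$ are dense in
$G^{\mathrm{sc}}(\mathbb{R})$. So the orbit is dense in the component of $[z,b]$.
\end{proof}

\subsection{The hull}

Let $\UU\subset S^{\an}$ be a domain with finitely many connected components. Put
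$R_k=H^0(\UU,\omega^k)$ and $R=\bigoplus_{k\geq0}R_k$.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item $\UU$ is Hecke-stable.
\item $\dim R_k=O(k^d)$.
\end{enumerate}
\end{assumption}

We keep this assumption until the end of the section. On each component of $\UU$,
the ratios of two sections of the same power of $\omega$ form a field. Let
$F(\UU)$ be the product of these fields. It is a ring of meromorphic functions on
$\UU$, and an algebra over the ring $C(S)$ of rational functions on $S$.

\begin{lemma}\label{lem: field}\leavevmode
\begin{enumerate}
\item $F(\UU)$ is finite over $C(S)$.
\item For a vector bundle $\EE$ on $S$, every section over $\UU$ lies in
$\EE\otimes_{\OO_S}F(\UU)$.
\item For a finite \'etale $q:T\to S$, we have
$F(q^{-1}\UU)=F(\UU)\otimes_{C(S)}C(T)$, where the left side is formed using
$q^*\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $\UU$ and $S$ are connected. Let $f_1/f_0,\dots,f_m/f_0$
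be linearly independent over $C(S)$, with all $f_i\in R_a$. Then
\[ \dim R_{k+a}\geq m\dim H^0(S^{\min},\omega^k) \]
for all $k$. Since $\omega$ is ample, Assumption \ref{ass}(2) bounds $m$.

(2) This holds for powers of $\omega$ by definition, and follows in general from
\eqref{eq: copres}.

(3) The right side is a finite product of fields. It injects into the ring of
meromorphic functions on $q^{-1}\UU$, because $q_*\OO_T$ is locally free. It is
contained in the left side, because $q^*\omega$ is ample. The other inclusion
follows from (2) applied to the bundles $q_*q^*\omega^k$.
\end{proof}

\begin{defprop}\label{def: hull}
The \emph{hull} of $\UU$ is the normalization $S'$ of $S$ in $F(\UU)$. It is
finite \'etale over $S$, and the inclusion of $\UU$ has a canonical lift
$\sigma:\UU\to S'^{\an}$.
\end{defprop}
\begin{proof}
By Lemma \ref{lem: field}(1), $S'\to S$ is finite. We are in characteristic zero,
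so its branch locus $B\subset S$ is nowhere dense. Let $q_1,q_2:T\to S$ be a
Hecke correspondence. Normalization commutes with \'etale base change. So by
Lemma \ref{lem: field}(3), both $q_1^*S'$ and $q_2^*S'$ are the normalization of
$T$ in $F(q_1^{-1}\UU)=F(q_2^{-1}\UU)$. Hence $B$ is Hecke-stable, and it is
empty by Lemma \ref{lem: dense}.

Let $S_0\subset S$ be an affine open with preimage $S_0'$. An element of
$\OO(S'_0)\subset F(\UU)$ is a meromorphic function on $\UU\cap S_0^{\an}$ which
is integral over $\OO(S_0)$. It is analytic, since $\UU$ is normal. The resulting
maps $\UU\cap S_0^{\an}\to S_0'^{\an}$ glue to $\sigma$.
\end{proof}

\subsection{Poles}

We can now regard the elements of $R_k$ as rational sections of $\omega^k$ on
$S'$, and $\sigma^*$ is the inclusion $H^0(S',\omega^k)\subset R_k$. Let
$\mathcal{P}$ be the set of prime divisors of $S'$ along which some homogeneous
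element of $R$ has a pole. The next proof is modelled on Bernstein's bound for
the length of a holonomic $\mathcal{D}$-module.

\begin{lemma}\label{lem: poles}
The set $\mathcal{P}$ is finite.
\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be the bundle of differential operators of order at most one on
$\omega$. Fix $c\geq1$ such that $\mathcal{A}\otimes\omega^c$ is globally
generated on $S$. By the Leibniz rule, a global section $\partial$ gives
operators $\omega^k\to\omega^{k+c}$ for all $k$. They act on $R$. Since $S'\to S$
is \'etale, they preserve regularity along any divisor $P$ of $S'$. If the symbol
of $\partial$ is not tangent to $P$, then $\partial$ raises a positive pole order
along $P$ by exactly one.

Let $P_1,\dots,P_m\in\mathcal{P}$ be distinct. Choose $\partial_i$ not tangent to
$P_i$, and a homogeneous $f_i\in R$ with a pole along $P_i$. After multiplying by
sections of powers of $\omega$ on $S'$, we may assume that all $f_i$ lie in one
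$R_a$ and that $f_i$ is regular along $P_j$ for $j\neq i$.

Let $N_{i,n}\subset H^0(S',\omega^n)$ be a complement to the sections vanishing
on $P_i$. The closure of $P_i$ in the normalization of $S^{\min}$ in $S'$ has
$\omega$-degree at least one. Thus $\dim N_{i,n}\geq n^{d-1}/(2(d-1)!)$ for large
$n$. The sum
\[ \sum_{i=1}^m\ \sum_{0\leq j\leq(k-a)/c}N_{i,\,k-a-jc}\cdot\partial_i^jf_i
\ \subset R_k \]
is direct. Indeed, along $P_i$ the non-zero terms with index $i$ have distinct
positive pole orders, and the other terms are regular. Therefore
\[ \liminf_{k\to\infty}\ k^{-d}\dim R_k\geq\frac{m}{2c\,d!}, \]
and Assumption \ref{ass}(2) bounds $m$.
\end{proof}

\begin{proposition}\label{prop: hull}
For every vector bundle $\EE$ on $S'$, the map
$\sigma^*:H^0(S',\EE)\to H^0(\UU,\sigma^*\EE)$ is bijective. Moreover:
\begin{enumerate}
\item Every section over $\UU$ of a vector bundle on $S$ is classical.
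\item For a finite \'etale $q:T\to S$, the induced map
$q^{-1}\UU\to(T\times_SS')^{\an}$ is bijective on sections of vector bundles, and
hence on connected components.
\end{enumerate}
\end{proposition}
\begin{proof}
For a finite \'etale $q:T\to S$, define a set $\mathcal{P}_T$ of prime divisors
of $T\times_SS'$ in the same way as $\mathcal{P}$, using $q^{-1}\UU$. It contains
all divisors above $\mathcal{P}$, as one sees by pulling back elements of $R$. It
contains no others, by \eqref{eq: copres} applied to $q_*q^*\omega^k$.

Let $B\subset S$ be the union of the images of the members of $\mathcal{P}$. It
is closed and nowhere dense by Lemma \ref{lem: poles}. For a Hecke
correspondence, both $q_1^{-1}(B)$ and $q_2^{-1}(B)$ are the union of the images
of the members of $\mathcal{P}_T$. So $B$ is empty by Lemma \ref{lem: dense}.
Since $S'$ is normal, $R_k=H^0(S',\omega^k)$ for all $k\geq0$. The case of a
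general $\EE$ follows from \eqref{eq: copres}.

For (1), note that $\sigma$ maps each component of $\UU$ isomorphically onto a
component of its preimage in $S'^{\an}$. For (2), push vector bundles forward
from $T\times_SS'$ to $S'$. Connected components correspond to primitive
idempotents among the global functions.
\end{proof}

\section{The Hodge--Tate period map}\label{sec: HT}

\subsection{Set up}

Fix $K^p$ and let $\Sinf=\varprojlim_{K_p}(S_K^{\min})^{\an}$. This is a compact
Hausdorff space, and its projections to finite level are open and surjective. A
$C$-point of $\Sinf$ is a compatible system of $C$-points. Every $C$-point at
finite level lifts to one.

Let $\mathrm{LG}$ be the Grassmannian of Lagrangian subspaces of $C^{2g}$. Give
the Pl\"ucker bundle $\OO(1)$ the metric defined by the maximum of the Pl\"ucker
coordinates. Let $J$ run over the $2^g$ subsets of $\{1,\dots,2g\}$ containing
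exactly one of $i$, $g+i$ for each $i$, and let $s_J$ be the corresponding
coordinate. The cell $\{s_J\neq0\}$ is the affine space of symmetric matrices.
Let $\BB_J(m)$ be its closed polydisc of radius $|p|^{-m}$. Then
$\BB_J(0)=\{\|s_J\|=1\}$, and these polydiscs cover $\mathrm{LG}^{\an}$. The flag
variety $\Fl$ of $(G,X)$ is a closed $G_C$-orbit of dimension $d$ in
$\mathrm{LG}$.

\begin{theorem}[{\cite[Theorems 3.3.18, 4.1.1]{Sch},
\cite[Theorem 2.1.3]{CS}}]\label{thm: HT}
There are a continuous map $\pi:\Sinf\to\Fl^{\an}$, sending $C$-points to
$C$-points, and an isomorphism $\omega\cong\pi^*\OO(1)$, such that:
\begin{enumerate}
\item $\pi$ is compatible with change of $K^p$ and invariant under $G(\A_f^p)$.
\item For small $K_p$, the set $\pi^{-1}(\BB_J(m))$ is the preimage of an
affinoid domain in $(S_K^{\min})^{\an}$.
\item On $\pi^{-1}(\BB_J(m))$, the pullbacks of the coordinate functions (resp.\
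of $s_J$) are uniform limits of functions (resp.\ sections of $\omega$) on these
affinoids, as $K_p$ shrinks.
\end{enumerate}
\end{theorem}

\begin{remark}
For the Siegel datum, \cite{Sch} gives (2) and (3) with $m=0$. The case of any
$m$ follows because $\BB_J(m)$ is a $\GSp_{2g}(\Q_p)$-translate of $\BB_J(0)$.
Both properties pull back along the finite morphisms from $S_K^{\min}$ to the
Siegel minimal compactifications. By \cite{CS} the dense open Shimura variety
maps to $\Fl$, so all of $\Sinf$ does.
\end{remark}

A compact domain $V\subset\Fl^{\an}$ is a finite union of rational subdomains of
the affinoids $\Fl\cap\BB_J(0)$. A rational subdomain does not change under a
small perturbation of its defining functions. So for small $K_p$, the set
$\pi^{-1}(V)$ is the preimage of a compact domain $S_K^{\min}(V)$. Put
$S_K(V)=S_K^{\min}(V)\cap S_K^{\an}$. This domain is Hecke-stable, and extension
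across the boundary gives
\begin{equation}\label{eq: Koecher}
H^0(S_K(V),\omega^k)=H^0(S_K^{\min}(V),\omega^k).
\end{equation}
In particular $S_K(V)$ has finitely many connected components.

\subsubsection{}
Put $B_J=\Fl\cap\BB_J(1)$ and $B'_J=\Fl\cap\BB_J(2)$. For $\eps\in|C^{\times}|$,
let
\[ G_{\eps}=\{\gamma\in G(C)\subset\mathrm{GL}_{2g}(C):\|\gamma-1\|\leq\eps\}. \]
We always take $\eps$ small enough for the following to hold: the exponential
identifies $G_{\eps}$ with the $C$-points of a closed polydisc, $G_{\eps}$
preserves each $B_J$, and $\|s_J\|$ is constant on its orbits in $B_J$. These
groups act isometrically on $\OO(1)$, and $G_{\eps}$ is normal in $G_{\eps_0}$
for $\eps\leq\eps_0$.

Elements of $G_{\eps}$ move points by a distance at most $\eps$. So a given
compact domain is $G_{\eps}$-stable for small $\eps$. Conversely, there is
$\delta>0$ such that every orbit $G_{\eps}x$ contains the $\delta$-ball around
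$x$ in $\Fl(C)$. Indeed, $(\gamma,x)\mapsto(\gamma x,x)$ is smooth, so the image
of $G_{\eps}\times\Fl$ is a quasi-compact open subspace of the rigid space
$\Fl\times\Fl$. It contains the diagonal, and hence a tube around it.

\subsection{Finite approximations}

\begin{lemma}\label{lem: approx}
Fix $J$ and $\eps$. For small $K_p$, there are a finite morphism
$\pi_K:S_K^{\min}(B_J)\to B_J$ and a generator $s_{J,K}$ of $\omega$ on
$S_K^{\min}(B_J)$ such that
\[ \pi_K(y)\in G_{\eps}\,\pi(y),\qquad |(s_{J,K}/\pi^*s_J)(y)-1|\leq\eps \]
for all $C$-points $y$ of $\pi^{-1}(B_J)$. In particular
$\pi_K^{-1}(W)=S_K^{\min}(W)$ for a $G_{\eps}$-stable compact domain
$W\subset B_J$.
\end{lemma}
\begin{proof}
The section $s_{J,K}$ is provided by Theorem \ref{thm: HT}(3).

The variety $Y=\Fl\cap\{s_J\neq0\}$ is smooth and closed in an affine space.
Choose a complement $N$ to its tangent bundle in the trivial bundle. The map
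$(x,v)\mapsto x+v$ from $N$ to the affine space is \'etale along the zero
section. As in \cite{Kie}, it gives an analytic retraction $\rho$ from a thin
tube around $B'_J$ onto $B'_J$. Approximate the coordinates of $\pi$ by a tuple
$z_K$ of functions on $S_K^{\min}(B'_J)$, and put
\[ \pi_K=\rho\circ z_K:S_K^{\min}(B'_J)\to B'_J. \]
If the approximation is good enough, then $\pi_K$ is defined and
$\pi_K(y)\in G_{\eps}\pi(y)$ for all $y$. Compact domains are determined by their
$C$-points, so the last assertion follows. In particular
$\pi_K^{-1}(B_J)=S_K^{\min}(B_J)$.

It remains to prove finiteness over $B_J$. The set $B_J$ lies in the topological
interior of $B_J'$, the map $\pi$ is continuous, and the projection to finite
level is open. So $S_K^{\min}(B_J)$ lies in the topological interior of
$S_K^{\min}(B'_J)$. Since $S_K^{\min}$ is proper, this is the interior of the
affinoid $S_K^{\min}(B'_J)$ relative to $C$. Hence $\pi_K^{-1}(B_J)\to B_J$ is a
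morphism of affinoids without boundary. Such a morphism is finite
\cite[Proposition 3.1.3, Corollary 2.5.13]{Ber}.
\end{proof}

\subsection{Fiberwise maxima}

Let $V$ be a $G_{\eps}$-stable compact domain and
$f\in H^0(S_K^{\min}(V),\omega^k)$, with $k\geq0$. For $x\in V(C)$ put
\[ M_{\eps}f(x)=\sup\{\|f(y)\|:y\in\Sinf(C),\ \pi(y)\in G_{\eps}x\}, \]
where the metric is pulled back from $\OO(1)$ and $\sup\emptyset=0$. This
function does not change when $f$ is pulled back to a smaller $K_p$.

\begin{proposition}\label{prop: psh}
Let $W\subset V\cap B_J$ be a $G_{\eps}$-stable affinoid domain. There are
functions $h_j\in\OO(W)$ tending to zero and bounded integers $e_j\geq1$ such
that
\begin{equation}\label{eq: psh}
M_{\eps}f(x)=\|s_J(x)\|^k\,\max_j|h_j(x)|^{1/e_j},\qquad x\in W(C).
\end{equation}
In particular $M_{\eps}f$ extends to a continuous function on $W$.
\end{proposition}
\begin{proof}
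Shrink $K_p$ and take $\pi_K$ and $s_{J,K}$ from Lemma \ref{lem: approx}. Then
$\phi=f/s_{J,K}^k$ is a function on $\pi_K^{-1}(W)$, and
\[ M_{\eps}f(x)=\|s_J(x)\|^k\,\sup_{\gamma\in G_{\eps}}\
\max_{\pi_K(y)=\gamma x}|\phi(y)|. \]
The affinoid $\pi_K^{-1}(W)$ is reduced of pure dimension $d$, and it is finite
over the normal affinoid $W$ of pure dimension $d$. So its algebra is a
torsion-free $\OO(W)$-module. On each component of $W$, let
$T^n+a_1T^{n-1}+\dots+a_n$ be the characteristic polynomial of $\phi$ over the
fraction field. By normality the $a_i$ are analytic, and the roots of the
polynomial at a point $x$ are exactly the values of $\phi$ on $\pi_K^{-1}(x)$.
Thus
\[ \max_{\pi_K(y)=x}|\phi(y)|=\max_i|a_i(x)|^{1/i}. \]
Let $t$ be coordinates identifying $G_{\eps}$ with the unit polydisc, and expand
\[ a_i(\gamma x)=\sum_{\alpha}h_{i,\alpha}(x)\,t(\gamma)^{\alpha},
\qquad h_{i,\alpha}\in\OO(W),\quad h_{i,\alpha}\to0. \]
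Then $\sup_{\gamma}|a_i(\gamma x)|=\max_{\alpha}|h_{i,\alpha}(x)|$, which gives
\eqref{eq: psh}.
\end{proof}

\begin{corollary}\label{cor: components}
Let $V$ be a connected compact domain and $W\subset V$ a non-empty compact
domain. Then every connected component of $S_K^{\min}(V)$ meets the image of
$\pi^{-1}(W)$.
\end{corollary}
\begin{proof}
Let $e$ be the characteristic function of the component. Cover $V$ by finitely
many affinoid domains, each inside some $B_J$. Choose $\eps$ such that they and
$W$ are $G_{\eps}$-stable. By Proposition \ref{prop: psh} and the density of
$C$-points, $M_{\eps}e$ extends to a continuous function $V\to\{0,1\}$. It is not
identically zero, so it is identically one. Evaluate it at a point of $W(C)$.
\end{proof}

\section{Neighbourhoods of complete subvarieties}\label{sec: curves}

Let $Z\subset\Fl$ be non-degenerate, and let $V$ be a connected compact domain
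which is a neighbourhood of $Z$. Any finitely many points of $Z$ lie on a
connected curve in $Z$. So in subsections \ref{ss: curves}--\ref{ss: count} we
may assume that $Z$ is a connected, possibly reducible, curve.

For each $J$, choose equations $F_i$ of $Z\cap B_J$ in $B_J$, and put
\[ W_J=\{x\in B_J:|F_i(x)|\leq\delta\ \text{for all}\ i\}. \]
By compactness, these affinoids lie in $V$ for small $\delta\in|C^{\times}|$. Fix
such a $\delta$, and fix $\eps_0$ such that $V$ and all $W_J$ are
$G_{\eps_0}$-stable. Below, $f$ is any element of
$H^0(S_K^{\min}(V),\omega^k)$, and constants do not depend on $f$ or $k$.

\subsection{Curves}\label{ss: curves}

We use the following form of the maximum principle. Let $h$ be an analytic
function on an open subset of the analytification of a smooth projective curve.
If $|h|$ has a positive local maximum at a point, then $|h|$ is constant near
that point. This holds because $\log|h|$ is harmonic where $h\neq0$, see
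\cite[\S\S 2.3, 3.1]{Thu}.

\begin{lemma}\label{lem: Harnack}
Let $\eps\leq\eps_0$ and $z\in Z(C)$. There is $c\geq1$ such that
\[ M_{\eps}f(\gamma z')\leq c^k\,M_{\eps}f(\gamma z)
\qquad\text{for all } z'\in Z(C),\ \gamma\in G_{\eps_0}. \]
\end{lemma}
\begin{proof}
By passing from one irreducible component to the next, we may assume that $Z$ is
irreducible. Let $\nu:Y\to Z$ be the normalization and $y_0$ a point above $z$.
Choose a closed disc $D\subset Y^{\an}$ centered at $y_0$ with
$\nu(D(C))\subset G_{\eps}z$. Let $D^{\circ}$ be the open disc with the same
center and radius, and put $Y'=Y^{\an}\setminus D^{\circ}$. Choose sections
$t_1,\dots,t_r$ generating $\nu^*\OO(-1)$ on the affine curve
$Y\setminus\{y_0\}$. The function $\max_i\|t_i\|$ is continuous and positive on
the compact set $Y'$. Let $c$ be the ratio of its maximum to its minimum there.

Fix $\gamma\in G_{\eps_0}$. It identifies $(\gamma\nu)^*\OO(1)$ with
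$\nu^*\OO(1)$ isometrically. The interiors of the sets $\nu^{-1}(B_J)$ cover
$Y^{\an}$, and $\gamma\nu$ maps $\nu^{-1}(B_J)$ into $W_J$. So by Proposition
\ref{prop: psh}, $u=M_{\eps}f\circ\gamma\nu$ is a continuous function on
$Y^{\an}$. It is constant on $D$, because $\gamma$ normalizes $G_{\eps}$.

Put $\psi_i=u\,\|t_i\|^k$. By \eqref{eq: psh}, locally on
$Y^{\an}\setminus\{y_0\}$ we have
\[ \psi_i=\max_j|\tilde h_j|^{1/e_j},\qquad
\tilde h_j=(h_j\circ\gamma\nu)\cdot\big(t_i\cdot(\gamma\nu)^*s_J\big)^{ke_j}, \]
and the $\tilde h_j$ are analytic functions. Suppose that $\psi_i$ has a positive
local maximum at a point, and choose $j$ attaining the maximum in the formula at
that point. Then $|\tilde h_j|$ has a local maximum there too. It is therefore
locally constant, and so is $\psi_i$.

Let $\Sigma\subset Y'$ be the compact set where $\psi_i|_{Y'}$ is maximal. If
$\Sigma$ did not meet $D$, then the maximum would be positive and $\Sigma$ would
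be open in $Y^{\an}$. This is impossible, since $Y^{\an}$ is connected. Thus each
$\psi_i|_{Y'}$ attains its maximum on $Y'\cap D$. It follows that
$u\leq c^ku(y_0)$ on $Y'$, and hence on $Y^{\an}$.
\end{proof}

\subsection{Chains}\label{ss: chains}

For $z\in Z(C)$, let $P_z\subset G_C$ be its stabilizer, and put
$Q_z=P_z(C)\cap G_{\eps_0}$.

\begin{lemma}\label{lem: generate}
There are $z_1,\dots,z_n\in Z(C)$ and $\eps_1\leq\eps_0$ such that
$G_{\eps_1}\subset Q_{z_1}\cdots Q_{z_n}$.
\end{lemma}
\begin{proof}
The groups $P_z$ are connected. By \cite[Proposition 2.2]{Bor}, they generate a
closed subgroup $H$ of the form $P_{z_1}\cdots P_{z_m}$. The group $H$ is
parabolic. Its image in the simple factor belonging to $\Fl_i$ contains two
different maximal parabolic subgroups, since $Z$ is non-degenerate. Hence
$H=G_C$.

The product map $\prod_iP_{z_i}\to G_C$ is then surjective, so it is smooth on a
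dense open set. This open set meets the Zariski dense subset $\prod_iQ_{z_i}$. By
the implicit function theorem, $E=Q_{z_1}\cdots Q_{z_m}$ has non-empty interior
in $G(C)$. Then $EE^{-1}$ is a neighbourhood of $1$ of the required form.
\end{proof}

Fix $z_0\in Z(C)$. In the next statement it is essential that $\eps_1$ does not
depend on $\eps$.

\begin{proposition}\label{prop: expand}
For every $\eps\leq\eps_0$ there is $c\geq1$ such that
\[ M_{\eps}f(\gamma z_0)\leq c^k\,M_{\eps}f(z_0)
\qquad\text{for all }\gamma\in G_{\eps_1}. \]
\end{proposition}
\begin{proof}
Let $c_0$ be a constant for which Lemma \ref{lem: Harnack} holds at
$z_0,\dots,z_n$. Write $\gamma=\gamma_1\cdots\gamma_n$ with
$\gamma_i\in Q_{z_i}$, and put $Z_i=\gamma_1\cdots\gamma_iZ$ and $Z_0=Z$. The
point $\gamma_1\cdots\gamma_iz_i=\gamma_1\cdots\gamma_{i-1}z_i$ lies on both
$Z_i$ and $Z_{i-1}$. Hence
\[ \sup_{Z_i(C)}M_{\eps}f\leq c_0^k\sup_{Z_{i-1}(C)}M_{\eps}f,\qquad
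\sup_{Z_0(C)}M_{\eps}f\leq c_0^k\,M_{\eps}f(z_0). \]
Since $\gamma z_0\in Z_n$, we can take $c=c_0^{n+1}$.
\end{proof}

\subsection{Counting sections}\label{ss: count}

\begin{proposition}\label{prop: nondegenerate}
The domain $S_K(V)$ satisfies Assumption \ref{ass}. In particular, Theorem
\ref{thm: hull} holds, and (1) implies (2) in Theorem \ref{thm: main}.
\end{proposition}
\begin{proof}
By \eqref{eq: Koecher}, it suffices to bound
$\dim H^0(S_K^{\min}(V),\omega^k)$. The other assertions then follow from
Proposition \ref{prop: hull}.

Choose $J$ with $z_0\in\BB_J(0)$. Choose a domain $D_2\subset V\cap B_J$,
isomorphic to the closed unit polydisc with center $z_0$, such that
$D_2(C)\subset G_{\eps_1}z_0$. Let $D_1\subset D_2$ be the polydisc of radius
$|p|$. Take $\eps\leq\eps_0$ such that both are $G_{\eps}$-stable. Apply Lemma
\ref{lem: approx} at a level $K'\subset K$, and let $A_i$ be the affinoid algebra
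of $\pi_{K'}^{-1}(D_i)$, with its supremum norm $|\cdot|_i$. All these choices
are independent of $k$.

Attach to $f$ the function $\phi=f/s_{J,K'}^k\in A_2$. The map $f\mapsto\phi$ is
injective, by Corollary \ref{cor: components} and normality. Since $\|s_J\|$ is
constant on $D_2$, Proposition \ref{prop: expand} gives
\begin{equation}\label{eq: concave}
|\phi|_2\leq c^k|\phi|_1.
\end{equation}

The $\OO(D_2)$-module $A_2$ is finite and torsion-free, so there is an injection
$\iota:A_2\to\OO(D_2)^{\oplus n}$. By flatness it induces an injection
$A_1\to\OO(D_1)^{\oplus n}$. Injections of finite modules over an affinoid
algebra are strict, and the supremum norm of a reduced affinoid algebra is a
Banach norm \cite[\S\S 3.7.3, 6.2.4]{BGR}. Hence there is $b$ such that, on
$A_2$,
\[ |\phi|_1\leq b\,|\iota\phi|_{D_1},\qquad |\iota\phi|_{D_2}\leq b\,|\phi|_2. \]
If $\iota\phi$ vanishes to order $t$ at $z_0$, then
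$|\iota\phi|_{D_1}\leq|p|^t|\iota\phi|_{D_2}$. Together with
\eqref{eq: concave}, this gives
\[ |\phi|_2\leq b^2c^k|p|^t\,|\phi|_2. \]
Choose $t=O(k)$ with $b^2c^k|p|^t<1$. Then $f$ is determined by the Taylor
coefficients of $\iota\phi$ of degree less than $t$. Their number is
$n\binom{t+d-1}{d}=O(k^d)$.
\end{proof}

\subsection{Degenerate subvarieties}

The formal model in the next proof is of the kind introduced in
\cite[\S 2.1]{Sch}.

\begin{proposition}\label{prop: degenerate}
Suppose that $\Fl=\Fl_1\times\Fl'$ with $e=\dim\Fl_1\geq1$, and that
$Z\subset\{x\}\times\Fl'$. Let $W\subset\Fl_1^{\an}$ be a closed polydisc
centered at $x$, and put $V=W\times\Fl'$. For small $K_p$ and large $k$, some
section of $\omega^k$ over $S_K(V)$ is not classical. In particular, (2) implies
(1) in Theorem \ref{thm: main}.
\end{proposition}
\begin{proof}
Let $t=(t_1,\dots,t_e)$ identify $W$ with the unit polydisc. The sections $s_J$
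have no common zero, so together with the first projection they define a finite
morphism $\Fl\to\Fl_1\times\PP^N$, where $N=2^g-1$. Hence $V_J=V\cap\BB_J(0)$ is
affinoid, and the functions $t$ and $s_I/s_J$ map it finitely to a unit polydisc.

Apply Lemma \ref{lem: approx} for all $J$, with a small $\eps$. The affinoids
$S_K^{\min}(V_J)$ are then finite over these polydiscs, and
$S_K^{\min}(V_I\cap V_J)$ is the locus in $S_K^{\min}(V_J)$ where
$|(s_I/s_J)\circ\pi_K|=1$. So their rings of power-bounded functions glue to a
formal model $\mathfrak{U}$ of $S_K^{\min}(V)$. It is flat and topologically of
finite presentation over $\OO_C$, with reduced special fiber $\overline{U}$
\cite[\S 6.4.3]{BGR}. The sections $s_{J,K}$ generate a line bundle $\mathfrak{w}$
on $\mathfrak{U}$ extending $\omega$.

The approximations for different $J$ agree modulo the maximal ideal. They
therefore define a morphism $\overline{U}\to\A^e\times\PP^N$ which pulls $\OO(1)$
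back to $\mathfrak{w}$. It is finite by \cite[\S 6.3.5]{BGR}, and
$\overline{U}\to\A^e$ is surjective by Corollary \ref{cor: components}. By
Serre's theorems, for large $k$ we have $H^1(\overline{U},\mathfrak{w}^k)=0$, and
the module $H^0(\overline{U},\mathfrak{w}^k)$ has support $\A^e$. In particular
this module is infinite dimensional.

By finite presentation, there is a non-unit $\varpi$ dividing $p$ such that
$(\mathfrak{U},\mathfrak{w})$ modulo $\varpi$ is the base change of its special
fiber along $\overline{\mathbb{F}}_p\to\OO_C/\varpi$. The vanishing of $H^1$ then
lets us lift sections successively modulo all powers of $\varpi$. So the Banach
space $H^0(S_K^{\min}(V),\omega^k)$ is infinite dimensional, and its dimension is
uncountable.

On the other hand, $S_K$ has countably many finite \'etale covers $T$. For each
of them, $H^0(T,\omega^k)$ is finite dimensional and the preimage of $S_K(V)$ has
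finitely many components. So the classical sections span a space of countable
dimension.
\end{proof}

\section{Siegel modular varieties}\label{sec: Siegel}

In this section $G=\GSp_{2g}$ with $g\geq2$. Then $\Fl=\mathrm{LG}$ has one
factor, so every connected closed subvariety of positive dimension is
non-degenerate.

\subsection{The level of the hull}

\begin{proposition}\label{prop: Siegel}
Let $V$ be as in Theorem \ref{thm: Siegel}, and let $S'$ be the hull of $S_K(V)$.
For small $K_p'\subset K_p$, the pullback of $S'$ to $S_{K'_pK^p}$ is a disjoint
union of copies of connected components of $S_{K'_pK^p}$. In particular, Theorem
\ref{thm: Siegel} holds.
\end{proposition}
\begin{proof}
Every arithmetic subgroup of $\Sp_{2g}(\Q)$ is a congruence subgroup \cite{BMS}.
So $S'$ splits over some level $K'_pK'^p$. By Proposition \ref{prop: hull}(2), we
may replace $K_p$ by $K'_p$, and we must show that $S'$ is then split.

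Let $(S^{\circ}_L)_L$ be a compatible system of components of the varieties
$S_{K_pL}$, where $L$ runs over the open subgroups of $K^p$. The group
$\Sp_{2g}(\A_f^p)$ acts on this tower, since the components are distinguished by
the similitude character. By Theorem \ref{thm: HT}(1), it acts on
\[ \Pi=\varprojlim_L\ \pi_0\big(S_{K_pL}(V)\cap(S_L^{\circ})^{\an}\big). \]
By Proposition \ref{prop: hull}(2), $\Pi$ is the finite set of sheets of the
split cover $S'\times_{S_K}S_L^{\circ}$, for small $L$. The kernel of the action
is thus an open normal subgroup of $\Sp_{2g}(\A_f^p)$, so it is the whole group.
The Galois group of the tower is a subgroup of $\Sp_{2g}(\A_f^p)$, so it fixes
every sheet. Hence $S'$ is split over $S^{\circ}_{K^p}$.

Now $\sigma$ matches each component of $S_K(V)$ with a copy of the component of
$S_K$ containing it. So Theorem \ref{thm: Siegel} follows from Theorem
\ref{thm: hull}.
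\end{proof}

\subsection{Multiplicative loci}

For an abelian variety $A$ with a trivialization of its Tate module, $\pi(A)$ is
the Hodge--Tate subspace $\operatorname{Lie}A\subset T_pA\otimes C$. Its
intersection with $T_pA$ is the Tate module of the multiplicative part of the
$p$-divisible group of the Raynaud extension of $A$, see
\cite[\S 3.3]{Sch} and \cite[Theorem B]{SW}.

Let $\Lambda\subset\Z_p^{2g}$ be an isotropic direct summand of rank $r$, and let
$K_p$ be the stabilizer of $\Lambda/p^n$ in $\GSp_{2g}(\Z_p)$. Put
\[ Z_{\Lambda}=\{L\in\Fl:\Lambda\subset L\}, \]
which is a Lagrangian Grassmannian of genus $g-r$. Let
$\mathcal{M}\subset(S_K^{\min})^{\an}$ be the image of $\pi^{-1}(Z_{\Lambda})$.
Away from the boundary, this is the locus where the level subgroup $\Lambda/p^n$
is multiplicative. For $g=2$ and $r=1$ it is the locus studied in \cite{Pil}.

\begin{corollary}\label{cor: mult}
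Let $r\leq g-1$, let $\mathcal{N}$ be an open neighbourhood of $\mathcal{M}$ all
of whose components meet $\mathcal{M}$, and let $\EE$ be a vector bundle on
$S_K$. Then every section of $\EE$ over $\mathcal{N}\cap S_K^{\an}$ is classical.
In Definition \ref{def: classical} one can take $T=S_{K'_pK^p}$, with $K'_p$
depending only on $\mathcal{N}$.
\end{corollary}
\begin{proof}
The space $\Sinf$ is compact. So the preimage of $\mathcal{N}$ contains
$\pi^{-1}(V)$ for some connected compact domain $V$ which is a neighbourhood of
$Z_{\Lambda}$. We have $\dim Z_{\Lambda}>0$. By Theorem \ref{thm: Siegel}, at a
suitable level $K'=K'_pK^p$ the pullback of the section agrees with a global
algebraic section on each component of $S_{K'}(V)$. By normality, they agree on
the component of the preimage of $\mathcal{N}\cap S_K^{\an}$ which contains it.
Every component of $\mathcal{N}$ is reached in this way.
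\end{proof}

\subsection{The $p$-rank zero locus}

Let $\Omega\subset\Fl^{\an}$ be the open set of Lagrangians containing no
non-zero vector of $\Q_p^{2g}$. At any level $K$, the image $\mathcal{T}$ of
$\pi^{-1}(\Omega)$ is the open set of abelian varieties with good reduction of
$p$-rank zero. For $g=2$ it is the supersingular tube.

\begin{corollary}\label{cor: rank zero}
Let $\EE$ be a vector bundle on $S_K$. Every section of $\EE$ over a connected
component of $\mathcal{T}$ is classical, with $T=S_{K'_pK^p}$ for some $K'_p$.
\end{corollary}
\begin{proof}
Choose a $C$-point $y\in\Sinf$ above the component, and put $L=\pi(y)$. For
$w\in\PP^{2g-1}(\Q_p)$ we have $w\notin L=L^{\perp}$, so $w^{\perp}\cap L$ is a
hyperplane in $L$. These hyperplanes form a compact family, so they have finitely
many reductions. Since the residue field is infinite, some $v\in L$ lies on none
of them. Then $v^{\perp}$ contains no non-zero rational vector.

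Choose a hyperplane $H\subset L$ containing $v$, which is possible because
$g\geq2$. The Lagrangians containing $H$ form a projective line $Z$ through $L$.
They all lie in $v^{\perp}$, so $Z^{\an}\subset\Omega$. Choose a connected
compact domain $V\subset\Omega$ which is a neighbourhood of $Z$, and extend the
section by zero to $\mathcal{T}$. Apply Theorem \ref{thm: Siegel} to the
component of $S_{K'}(V)$ containing the image of $y$, and conclude as in
Corollary \ref{cor: mult}.
\end{proof}

\end{document}
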